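\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathcal E}
\newcommand{\n}{\mathfrak n}
\newcommand{\g}{\mathfrak g}
\newcommand{\p}{\mathbf p}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Ground states of superconducting films]{Periodic and non-periodic ground states\\ of superconducting films}
\author{Claude}
\date{Autonomous unpublished manuscript}

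\begin{document}
\begin{abstract}
We study the full Ginzburg--Landau functional on a wide infinite strip, for any type~II material and any applied field strictly between the second and third critical fields. If the applied field is uniform, we prove that the ground state is unique up to gauge and translation, and that it is a periodic row of vortices on the middle line. If the field changes sign across a magnetic barrier, we prove that all ground states share a rotation number which depends continuously on the geometry. For uncountably many geometries, no ground state is periodic.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation}
Between its second and third critical fields, a type~II superconductor is normal except in thin sheaths. A sheath forms along the surface~\cite{SJdG}. Assaad, Kachmar and Persson-Sundqvist~\cite{AKP} showed that one can also form along a \emph{magnetic barrier}, a curve across which the applied field jumps and changes sign. In their energy asymptotics, each sheath contributes separately.

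The energy asymptotics do not see what happens between two parallel sheaths. Their phases rotate at different speeds, so vortices must appear, and translation invariance is lost. Do these vortices form a crystal? This is an instance of a central question of the theory since Abrikosov~\cite{Ab}: whether minimizing the Ginzburg--Landau energy forces periodicity. We answer it for thick films. The answer is yes for two sheaths, and in general no for three.

\subsection{The functional and the set-up}
Let $\kappa$ be the Ginzburg--Landau (GL) parameter, $H=b\kappa$ the intensity of the applied field, and $B_0$ its profile. With $(\kappa H)^{-1/2}$ as unit of length, the functional of~\cite{AKP} becomes
\begin{equation}\label{eq:GL}
\E(u,A;D)=\int_D\g\,,\qquad \g=|\nabla_Au|^2-\lambda|u|^2+\frac\lambda2|u|^4+K(B-B_0)^2\,,
\end{equation}
where $\nabla_A=\nabla-iA=(D_1,D_2)$, $B=\curl A$, $\lambda=1/b$ and $K=b\kappa^2$. Let $\Theta_0\approx0.59$ be the de\,Gennes constant, that is, the minimum over $\xi$ of the first Neumann eigenvalue of $-\frac{d^2}{dy^2}+(y-\xi)^2$ on $\R_+$.

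\begin{assumption}\label{ass}
Throughout the paper, $\kappa\geq1/\sqrt2$ and $1<b<\Theta_0^{-1}$ are fixed. Equivalently,
\[\Theta_0<\lambda<1\quad\text{and}\quad 2\lambda K\geq1\,.\]
\end{assumption}

The cross section of the film is $\Omega=\R\times I$, with coordinates $(x,y)$. We consider two cases:
\begin{itemize}
\item[(F)] \emph{uniform field}: $I=(-d/2,d/2)$ and $B_0=1$;
\item[(B)] \emph{magnetic barrier}: $I=(-d_1,d_2)$ and $B_0=\sgn y$.
\end{itemize}
A \emph{ground state} is a configuration $U=(u,A)\in H^1_{\rm loc}(\overline\Omega)$ with $|u|\leq1$, whose energy cannot be lowered by a modification on a bounded subset of $\overline\Omega$. No periodicity, symmetry, flux or behaviour at infinity is prescribed. Local limits of minimizers on $(-R,R)\times I$, as $R\to\infty$, are ground states. We call $U$ \emph{periodic} if a non-trivial translate of $U$ is gauge equivalent to $U$.

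\subsection{Earlier results}
The energy of a single sheath in the limit $\kappa\to\infty$ was studied in~\cite{Pan,AH}; see also~\cite{FH}. Correggi and Rougerie~\cite{CR} proved that it is given by a one-dimensional problem for all $b\in(1,\Theta_0^{-1})$. For films, much of the mathematical literature concerns solutions independent of $x$ (see~\cite{BH,AT}).

In the plane, vortex lattices have been constructed within classes of periodic functions (see~\cite{TS}), and Sandier and Serfaty~\cite{SS} reduced the arrangement of vortices to a Coulomb problem in an asymptotic regime. Recent preprints establish the optimality of the triangular lattice for that problem~\cite{OAI}, and study it in the lowest Landau level~\cite{LLL}. They concern limiting models. We know of no earlier proof that the unconstrained ground states of~\eqref{eq:GL} in a film are periodic vortex arrays, or that they can fail to be periodic.

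\subsection{Expected behaviour of a film}
At the onset of superconductivity in a thick film, the linearized equation has two lowest modes, one at each face. Their sum vanishes at equally spaced points of the middle line. This picture is classical (see Fink~\cite{Fi} and~\cite[Section~4.10]{Ti}), and Boeck and Chapman~\cite{BC} carried out the weakly nonlinear analysis of the bifurcation. We show that the picture is exact for the nonlinear ground state, at every field in Assumption~\ref{ass}.

\subsection{Main results}

\begin{theorem}[Crystallization]\label{thm:F}
There exists $d_0=d_0(\kappa,b)$ such that, in case {\rm(F)} with $d\geq d_0$, there is exactly one ground state up to gauge transformations and translations in $x$. It has a representative $(u,A)$ with the following properties, for some $\ell>0$.
\begin{enumerate}
\item $u(x+\ell,y)=-u(x,y)$, $A(x+\ell,y)=A(x,y)$ and $u(x,-y)=\overline{u(x,y)}$.
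\item The zeros of $u$ are exactly the points $(n\ell,0)$, $n\in\Z$. They are non-degenerate and have degree one.
\item $2\pi/\ell=d-2\xi_*+o(1)$ as $d\to\infty$, where $\xi_*$ is the constant in~\eqref{eq:xi}.
\end{enumerate}
\end{theorem}

A periodic array of barriers then produces a two-dimensional crystal.

\begin{corollary}[Striped fields]\label{cor:stripes}
Let $d\geq d_0$, $\Omega=\R^2$, and $B_0=(-1)^m$ for $|y-md|<d/2$, $m\in\Z$. There is a ground state which is periodic under $\ell\Z\times2d\Z$, and whose zeros are the points $(n\ell,md)$, with degree $(-1)^m$. Up to gauge and translation in $x$, it is the unique minimizer of the energy per unit area among all configurations periodic under some lattice $\ell'\Z\times2Nd\Z$, with $\ell'>0$ and $N\geq1$.
\end{corollary}

In case (B) there are two layers, $I_1=(-d_1,0)$ and $I_2=(0,d_2)$. If $u$ has no zeros on the two sides of a layer $I_l=(y_{l-1},y_l)$, we define its \emph{phase difference} by
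\begin{equation}\label{eq:phi}
\phi_l(x)=B_0|_{I_l}\Big(\arg u(x,y_{l-1})-\arg u(x,y_l)+\int_{I_l}A_2(x,y)\,dy\Big)\,,
\end{equation}
with continuous arguments. It is gauge invariant, and is defined up to a multiple of $2\pi$. Its increments, divided by $2\pi$, count the vortices in $I_2$ and the antivortices in $I_1$.

\begin{theorem}[Failure of crystallization]\label{thm:B}
There exists $d_0=d_0(\kappa,b)$ such that the following holds in case {\rm(B)} when $d:=\min(d_1,d_2)\geq d_0$. Ground states exist, their phase differences are well defined, and the limit
\[r(d_1,d_2)=\lim_{x\to\pm\infty}\frac{\phi_2(x)}{\phi_1(x)}\]
exists and is the same for all ground states. The function $r$ is continuous, and
\[r(d_1,d_2)=\frac{d_2}{d_1}\big(1+\mathcal O(d^{-1/2})\big)\,.\]
If $r(d_1,d_2)$ is irrational, no ground state is periodic. For every $d_1\geq d_0$, this happens for uncountably many $d_2$.
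\end{theorem}

\begin{rem}
The statements on periodicity and uniqueness are exact, at fixed $\kappa$ and finite thickness. The interaction between the sheaths is exponentially small in $d$, and so is $|u|$ near the vortices. The threshold $d_0$ comes from a compactness argument and is not explicit. Thin films and fields $b\leq1$ are not covered.
\end{rem}

\subsection{Notation}
\begin{itemize}
\item The \emph{interfaces} are the lines $y=y_i$: the two faces of the film and, in case (B), the barrier. The distance to their union is $t=t(y)$.
\item The layer $I_l$ has width $d_l$ and midpoint $m_l$. In case (F) there is one layer, and $d_1=d$.
\item $j=\im(\bar u\nabla_Au)$, $h=K(B_0-B)$ and $\n=|\nabla_Au|^2+|u|^2+(B-B_0)^2$.
\item $\E(U;x_1,x_2)$ is the energy in $\{x_1<x<x_2\}$. A \emph{window} is such a set with $x_2-x_1=1$.
\item Unless stated otherwise, $c,C>0$ depend only on $\kappa$ and $b$, and $d$ is large.
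\end{itemize}

\subsection{Organization of the paper}
Section~\ref{sec:prel} contains a priori estimates. Section~\ref{sec:one} collects what we need about a single sheath. It adapts the cost function method of~\cite{CR}, which rests on the substitution of~\cite{LM}, to a variable induced field by means of Bogomolny's inequality~\cite{Bo}.

The main step is in Section~\ref{sec:loc}. If two ground states have the same phase differences at one value of $x$, then their whole difference is controlled by the difference of their induced fields at one point of each layer. The exponential weights used there come from spatial dynamics~\cite{Ki,Mi}. The exchange of ground states at a crossing is the classical device of Aubry--Mather theory (see~\cite{AL,Ba}). The main results are proved in Section~\ref{sec:main}, and the zeros are located in the appendix.

\section{Preliminaries}\label{sec:prel}

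\subsection{Gauges and compactness}\label{sec:gauge}
A ground state solves
\begin{equation}\label{eq:EL}
-\nabla_A^2u=\lambda(1-|u|^2)u\,,\quad \nabla h=(j_2,-j_1)\quad\text{in }\Omega\,,\qquad D_2u=h=0\quad\text{on }\partial\Omega\,.
\end{equation}
We mostly use \emph{axial gauges} $A=(-a,0)$, in which $D_1=\partial_x+ia$, $D_2=\partial_y$ and $B=\partial_ya$. We then write $U=(u,a)$. The values of $a$ on one horizontal line can be prescribed, and this determines $u$ up to a constant phase.

The energy does not involve $\partial_xA_1$. Hence two configurations can be glued along a vertical segment on which $u$ and $A_2$ have the same traces; a jump of $A_1$ is removed by mollification in $x$.

Since $|u|\leq1$, the first equation bounds $\nabla_Au$ in $L^2$ on unit balls. If $h$ is bounded in $L^2$ on a ball, the second equation bounds it in $H^1$, so $B$ is bounded in every $L^p$. Elliptic regularity in a Coulomb gauge then bounds $\nabla_Au$ in $L^\infty$ and $h$ in $C^{1,1/2}$ on a smaller ball. In a local axial gauge, $a$ is therefore Lipschitz and $u$ is bounded in every $W^{2,p}$.

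Thus a sequence of ground states with $h$ locally bounded in $L^2$ has a subsequence along which $u$ and $h$ converge in $C^1_{\rm loc}$ and $a$ converges locally uniformly. The limit is again minimal under compactly supported modifications. At fixed width, $h=-\int_{y_0}^yj_1$ is bounded in $L^2$ on windows. The same argument applies to minimizers on $(-R,R)\times I$, so ground states exist.

\subsection{A priori estimates}
The identity $\curl j+B|u|^2=2\im(\overline{D_1u}\,D_2u)$ gives
\begin{equation}\label{eq:bog}
|\nabla_Au|^2\geq\big|\curl j+B|u|^2\big|\,.
\end{equation}

\begin{lemma}\label{lem:coer}
For every Lipschitz function $\omega(x)\geq0$ with compact support,
\[c\int\omega\,\n\leq\int\omega\,\g+C\int|\omega'|\,\n+C\int_{\{t<1\}}\omega|u|^2\,.\]
\end{lemma}
\begin{proof}
Put $P=\frac\lambda2|u|^4+K(B-B_0)^2$. Since $2\lambda K\geq1$, we have $P\geq|B-B_0||u|^2$. Use~\eqref{eq:bog} with the factor $\omega B_0\min(t,1)$, which is Lipschitz and vanishes on the interfaces. Integration by parts gives
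\[\int\omega|\nabla_Au|^2\geq\int\omega(|u|^2-P)-\int_{\{t<1\}}\omega(|u|^2+|j|)-\int|\omega'||j|\,.\]
Apply this to the fraction $(1+\lambda)/2$ of the kinetic term of $\g$. What remains of $\g$ is $\frac{1-\lambda}2(|\nabla_Au|^2+|u|^2+P)$. Conclude with $|j|\leq|u||\nabla_Au|$ and Cauchy's inequality.
\end{proof}

\begin{proposition}\label{prop:apriori}
Every ground state satisfies $\int\n\leq C$ on every window. Moreover, $|u|+|h|\to0$ as $t\to\infty$, uniformly over all widths and all ground states.
\end{proposition}
\begin{proof}
Let $M(R)=\int_{\{|x|<R\}}\n$. Compare $U$ with the configuration that has $u=0$ and $B=B_0$ for $|x|<R$, with $u$ cut off in the two adjacent windows. This gives
\[\E(U;-R,R)\leq C\big(M(R+1)-M(R)\big)\,.\]
By Lemma~\ref{lem:coer}, there is $\vartheta<1$ such that
\begin{equation}\label{eq:hole}
M(R)\leq\vartheta M(R+1)+C(R+1)\,.
\end{equation}
At fixed width, $M$ grows at most linearly, by Section~\ref{sec:gauge}. Iteration gives $M(1)\leq C$.

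Now translate a sequence of ground states by points at which $t\to\infty$. A subsequence converges to a locally minimizing configuration on $\R^2$, with $B_0=\pm1$ and $\int\n\leq C$ on windows. The competitor above is still admissible. Indeed, we can cut off at large $|y|$ first the change of $a$, which takes place where the new $u$ vanishes, and then the change of $u$, both at arbitrarily small cost. There is no interface, so~\eqref{eq:hole} holds without its last term. Hence the limit has $\n=0$.
\end{proof}

\subsection{Exponential decay}

\begin{lemma}\label{lem:agmon}
There exist $\gamma\in(0,1)$ and $t_0>0$ with the following property. Let $(u,A)$ be a ground state, let $0\leq W\leq1$, and let $v$ be a bounded solution of
\[(-\nabla_A^2-\lambda+W)v=G\quad\text{in }\Omega\,,\qquad D_2v=0\quad\text{on }\partial\Omega\,.\]
If $\omega>0$ and $|\nabla\ln\omega|\leq\gamma$, then
\[\sup\omega(|v|+|\nabla_Av|)\leq C\sup_{\{t\leq t_0\}}\omega|v|+C\sup\omega|G|\,.\]
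\end{lemma}
\begin{proof}
Choose $t_0\geq2$ so that $B_0B\geq(1+\lambda)/2$ for $t\geq t_0-1$, and let $8\gamma^2=(1-\lambda)/4$. Put $\psi=\zeta e^{-2\gamma|z-z_0|}$, where $z=(x,y)$ and $\zeta$ increases from $0$ to $1$ as $t$ goes from $t_0-1$ to $t_0$. Testing the equation with $\psi^2v$ and applying~\eqref{eq:bog} to $\psi v$, we get
\[\frac{1-\lambda}2\int\psi^2|v|^2\leq\int|\nabla\psi|^2|v|^2+\int\psi^2|G||v|\,.\]
Hence
\[\int e^{-4\gamma|z-z_0|}|v|^2\leq C\int e^{-4\gamma|z-z_0|}\big(\mathbf 1_{\{t\leq t_0\}}|v|^2+|G|^2\big)\,.\]
Now use $\omega(z_0)\leq e^{\gamma|z-z_0|}\omega(z)$ and the local $W^{2,p}$ estimate near $z_0$.
\end{proof}

Take $v=u$, $W=\lambda|u|^2$ and $\omega=e^{\gamma t}$. Together with~\eqref{eq:EL} and the $L^2$ bound on $h$, this gives
\begin{equation}\label{eq:decay}
|u|+|\nabla_Au|\leq Ce^{-\gamma t}\,,\quad|\nabla h|\leq Ce^{-2\gamma t}\,,\quad|h|\leq Ce^{-2\gamma t}+Cd_l^{-1/2}\quad\text{in }\R\times I_l\,.
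\end{equation}

\subsection{The energy per unit length}

\begin{lemma}\label{lem:mean}
There is a number $\mathsf e$, depending on the widths, such that the following holds for $T=x_2-x_1\geq2$.
\begin{enumerate}
\item Every configuration with $|u|\leq1$ satisfies $\E(U;x_1,x_2)\geq\mathsf eT-C\int\n$, where the integral is over the first and the last window of $(x_1,x_2)\times I$.
\item Every ground state satisfies $|\E(U;x_1,x_2)-\mathsf eT|\leq C$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $E(T)$ be the infimum of $\E(\cdot;0,T)$ under the condition $u=0$ at both ends. It is subadditive and $-C|I|T\leq E(T)\leq0$, so $\mathsf e:=\inf E(T)/T=\lim E(T)/T$ exists. Cutting off $u$ in the end windows gives $\E\geq E(T)-C\int\n$, which proves~(1).

For a ground state, cut off $u$ just outside $(x_1,x_2)$ and insert an almost minimizer. This gives $\E\leq E(T)+C$. Dividing an interval of length $nT$ into $n$ parts, we get $n(E(T)-C)\leq E(nT)+C$. Hence $E(T)\leq\mathsf eT+C$.
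\end{proof}

\section{The Energy of a Single Sheath}\label{sec:one}

\subsection{The one-dimensional profile}
Let
\[\mathsf e_*=\inf_{f,a}\int_0^\infty\Big(f'^2+a^2f^2-\lambda f^2+\frac\lambda2f^4+K(a'-1)^2\Big)\,dy\,.\]
Since $\lambda>\Theta_0$, a small multiple of the de\,Gennes eigenfunction shows that $\mathsf e_*<0$. Take a minimizing sequence with $0\leq f\leq1$. The one-dimensional form of Lemma~\ref{lem:coer} bounds $\int\n$ from above and $\int_0^1f^2$ from below. So $a(0)$ is bounded, $|a(y)-y|\leq C(1+\sqrt y)$, and the sequence of functions $f$ is compact in $L^2$.

Thus there is a minimizer $(f,a_*)$ with $f>0$, which we fix. With $h_*=K(1-a_*')$, it satisfies
\begin{equation}\label{eq:1D}
f''=(a_*^2-\lambda+\lambda f^2)f\,,\qquad h_*'=-a_*f^2\,,\qquad f'(0)=h_*(0)=0\,.
\end{equation}
Since $a_*\to\infty$ and $h_*\in L^2$, the functions $f$, $f'$ and $h_*$ decay faster than any exponential. Integration by parts gives
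\begin{equation}\label{eq:ids}
\int a_*f^2=0\,,\qquad\int a_*'h_*=\int a_*^2f^2\,,\qquad\mathsf e_*=\int\Big(\frac{h_*^2}K-\frac\lambda2f^4\Big)\,.
\end{equation}
We set
\begin{equation}\label{eq:xi}
\xi_*=\lim_{y\to\infty}\big(y-a_*(y)\big)=-a_*(0)+\frac1K\int_0^\infty h_*\,.
\end{equation}

\begin{lemma}\label{lem:cost}
The function $w=2h_*/f^2$ satisfies $0\leq w<1$.
\end{lemma}
\begin{proof}
At a negative minimum of $h_*$ we would have $a_*=0$ and $h_*''=-(1-h_*/K)f^2<0$. Hence $h_*\geq0$. The function $F=f^2/2-h_*$ satisfies
\[F''=(f'+a_*f)^2+\big(1-\lambda+\lambda f^2-h_*/K\big)f^2\,.\]
This is positive for large $y$. It is also positive wherever $F\geq0$, because $2\lambda K\geq1$. As $F\to0$, the function $F$ is positive and decreasing for large $y$. Going backwards, it stays convex, decreasing and positive.
\end{proof}

We use two models on $\R\times J$. For a face, $J=\R_+$ and $B_0=1$. For the barrier, $J=\R$ and $B_0=\sgn y$; we then extend $f,a_*$ as even functions and $h_*,w$ as odd functions. In both models $(f,a_*)$ solves~\eqref{eq:EL} and $|w|<1$. Its energy per unit length, denoted by $\mathsf e_J$, is $\mathsf e_*$ or $2\mathsf e_*$. Every interface is brought to one of these models by a translation, a reflection in $y$, and the conjugation $(u,A,B_0)\mapsto(\bar u,-A,-B_0)$.

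\subsection{Minimizers of the model problems}

\begin{lemma}\label{lem:split}
Let $u\in C^1\cap H^2_{\rm loc}$, and let $\alpha=a-a_*$ be bounded and locally Lipschitz. Assume that $|u|+|\nabla_Au|+|\alpha_y|\leq Ce^{-\gamma|y|}$, and put $g=u/f$. Then
\[\E(u,a;x_1,x_2)\geq\mathsf e_J(x_2-x_1)+\Big[\int_Jwj_2\,dy\Big]_{x_1}^{x_2}+\mathcal D(x_1,x_2)\,,\]
where
\[\mathcal D(x_1,x_2)=\int_{x_1}^{x_2}\!\!\int_J(1-|w|)\Big(f^2|g_x+i\alpha g|^2+f^2|g_y|^2+\frac\lambda2f^4(1-|g|^2)^2+K\alpha_y^2\Big)\,.\]
\end{lemma}
\begin{proof}
By truncation and Fatou's lemma, we may assume that $u=0$ for large $|y|$. Write $g_1=g_x+i\alpha g$ and $\mathcal J=\big(\im(\bar gg_1),\im(\bar gg_y)\big)$. Insert $u=fg$ in the energy, integrate $ff'\partial_y|g|^2$ by parts, and use~\eqref{eq:1D} and~\eqref{eq:ids}. We obtain
\[\int_J\g\,dy=\mathsf e_J+\int_J\Big(f^2|g_1|^2+f^2|g_y|^2+\frac\lambda2f^4(1-|g|^2)^2+K\alpha_y^2-2h_*'\mathcal J_1-2h_*\alpha_y\Big)\,dy\,.\]
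We have $\partial_y\mathcal J_1=\partial_x\mathcal J_2-2\im(\bar g_1g_y)+\alpha_y|g|^2$. After an integration by parts, the last two terms therefore become
\[\partial_x(wj_2)-2wf^2\im(\bar g_1g_y)-wf^2(1-|g|^2)\alpha_y\,.\]
Conclude by Cauchy's inequality and $2\lambda K\geq1$.
\end{proof}

\begin{proposition}\label{prop:liouville}
Let $(u,a)$ be a ground state of one of the two models, and assume that $|u|+|\nabla_Au|+|h|\leq Ce^{-\gamma|y|}$. Then it is gauge equivalent to $(f,a_*)$.
\end{proposition}
\begin{proof}
Choose the gauge with $\alpha(x,0)=0$. Then $\alpha_y=(h_*-h)/K$, and Lemma~\ref{lem:split} applies. The competitors below have $a=a_*$ for $|x|<R$ and agree with $(u,a)$ for $|x|>R$. They are admissible: since $\alpha$ is bounded, cutting off the modification over $n<|y|<2n$ costs $o(1)$ as $n\to\infty$.

First take $f$ as order parameter for $|x|<R-1$, and interpolate linearly with $u$ in the end windows. The energy is at most $2R\mathsf e_J+C$, so $\mathcal D(-\infty,\infty)<\infty$. Hence, along a sequence $R\to\infty$, the translates of $(u,a)$ by $\pm R$ converge to configurations with $\mathcal D=0$. These have the form $(e^{i\theta_\pm}f,a_*)$, for which $j_2=0$.

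Now take $e^{i\theta(x)}f$ for $|x|<R-1$, with $\theta$ affine from $\theta_-$ to $\theta_+$, and interpolate as before. By~\eqref{eq:ids}, its energy per unit length is $\mathsf e_J+\theta'^2\int_Jf^2$. The competitor thus has energy $2R\mathsf e_J+o(1)$. Lemma~\ref{lem:split} gives $\mathcal D(-\infty,\infty)=0$.
\end{proof}

\begin{corollary}\label{cor:local}
Let $d\to\infty$, and centre a sequence of ground states at arbitrary points of an interface. After the symmetries above and a change of gauge, $(u,h)\to(f,h_*)$ in $C^1_{\rm loc}$ and $a\to a_*$ locally uniformly. In particular, for large $d$, every ground state has $|u|\geq f(0)/2$ on the interfaces, and
\begin{equation}\label{eq:dphi}
\phi_l'=B_0|_{I_l}\Big(\frac{j_1}{|u|^2}(x,y_{l-1})-\frac{j_1}{|u|^2}(x,y_l)+\int_{I_l}B\,dy\Big)=d_l+\mathcal O\big(d_l^{1/2}\big)\,.
\end{equation}
\end{corollary}
\begin{proof}
By~\eqref{eq:decay}, Proposition~\ref{prop:liouville} applies to every limit. For~\eqref{eq:dphi}, use $\partial_x\arg u=j_1/|u|^2-a$ and~\eqref{eq:decay}.
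\end{proof}

\subsection{The linearized problem}
Let $\nabla_*$ be the covariant gradient for $a_*$. The quadratic part of the energy at $(f,a_*)$, in the direction $V=(v,\alpha)$, is
\begin{multline*}
Q(V)=\int_{\R\times J}\Big(|v_x+ia_*v+i\alpha f|^2+|v_y|^2+2a_*f\alpha\re v\\
-\lambda(1-f^2)|v|^2+2\lambda f^2(\re v)^2+K\alpha_y^2\Big)\,.
\end{multline*}
It is continuous on the space $X$ with norm
\[\|V\|_X^2=\|v\|_2^2+\|\nabla_*v\|_2^2+\|\alpha_y\|_2^2+\|\alpha(\cdot,0)\|_{L^2(\R)}^2\,,\]
in which smooth compactly supported pairs are dense. By gauge invariance, the pairs $(i\theta f,-\theta')$ with $\theta=\theta(x)$ lie in the kernel of the associated bilinear form.

\begin{proposition}\label{prop:linear}
There is $\eta\in(0,\gamma/4)$ with the following property. If $e^{-2\eta|x|}V\in X$, and $Q(V,V')=0$ for all smooth compactly supported $V'$, then $V=(i\theta f,-\theta')$ for a real function $\theta(x)$.
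\end{proposition}
\begin{proof}
Subtracting such a pair, we may assume that $g=v/f$ satisfies
\begin{equation}\label{eq:constraint}
\int_0^1\im g(x,y)\,dy=0\quad\text{for a.e. }x\,.
\end{equation}
We claim that $Q(V)\geq c\|V\|_X^2$ for all $V\in X$ satisfying~\eqref{eq:constraint}. Expanding Lemma~\ref{lem:split} to second order and using density, we get
\[Q(V)\geq\int(1-|w|)\big(f^2|g_x+i\alpha|^2+f^2|g_y|^2+2\lambda f^4(\re g)^2+K\alpha_y^2\big)\,.\]
By~\eqref{eq:constraint}, $\int_0^1\alpha\,dy=\int_0^1\im(g_x+i\alpha)\,dy$. Poincar\'e's inequality in $y$ therefore gives, for every $R$,
\[\int_{\{|y|<R\}}(|v|^2+\alpha^2)\leq C_RQ(V)\,.\]
On the other hand, $|a_*'|\to1>\lambda$ at infinity. Using~\eqref{eq:bog} as in Lemma~\ref{lem:coer}, and then Cauchy's inequality, we find for large $R$
\[Q(V)\geq c\big(\|v\|_2^2+\|\nabla_*v\|_2^2\big)+K\|\alpha_y\|_2^2-C\int_{\{|y|<R\}}|v|^2-C\int(1+y^2)f^2\alpha^2\,.\]
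By the decay of $f$, the last term is at most $\frac K2\|\alpha_y\|_2^2+C\int_{\{|y|<R\}}\alpha^2$ in absolute value, if $R$ is large. The claim follows.

Let $\omega=e^{-2\eta|x|}$. By density, $Q(V,\omega^2V)=0$. Hence
\[c\|\omega V\|_X^2\leq Q(\omega V)=\int\omega'^2|v|^2\leq4\eta^2\|\omega V\|_X^2\,,\]
and $V=0$ if $\eta$ is small.
\end{proof}

\section{Comparison of Two Ground States}\label{sec:loc}

Two ground states $U$ and $\tilde U$ \emph{meet at} $(x_0,\tilde x_0)$ if $\phi_l(x_0)\equiv\tilde\phi_l(\tilde x_0)$ modulo $2\pi$ for every layer. In Sections~\ref{sec:diff} and~\ref{sec:key} we assume that they meet at $(0,0)$.

\subsection{The difference of the two states}\label{sec:diff}
Take both states in the axial gauge with $a(x,y_0)=0$, and adjust a constant phase so that $\tilde u/u>0$ at $(0,y_0)$. Since the states meet, $\tilde u/u>0$ at every point $(0,y_i)$.

We need a gauge in which the two potentials agree on all interfaces. Fix a smooth function $\tau$, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. Set
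\[\beta=\tilde B-B\,,\qquad\chi_l(x)=\int_0^x\!\!\int_{I_l}\beta\,,\qquad\tau_l(y)=\tau(y-m_l)\,,\qquad\Xi=\sum_l\tau_l\chi_l\,.\]
Let $\hat U=(\hat u,\hat A)=(e^{i\Xi}\tilde u,\tilde A+\nabla\Xi)$ and $(v,\p)=\hat U-U$. In the layer $I_l$,
\begin{equation}\label{eq:p}
p_1=-\int_{y_{l-1}}^y\beta+\tau_l\int_{I_l}\beta\,,\qquad p_2=\tau_l'\chi_l\,.
\end{equation}
Thus, except within distance one of a midline, $\p=(-\int_{y_i}^y\beta,0)$, where $y_i$ is the nearest interface. Since $\Xi(0,y)=0$,
\begin{equation}\label{eq:meet}
\hat u/u>0\quad\text{at every point }(0,y_i)\,.
\end{equation}
Define
\[\delta=\sup_\Omega e^{-\eta|x|}\Big(e^{\gamma t/2}(|v|+|\nabla_Av|)+|\beta|\Big)\,,\qquad\varrho(x)=\delta e^{\eta|x|}\,.\]
The number $\delta$ is finite, because $\p$ grows at most linearly in $x$. If $\delta=0$, the two states are gauge equivalent.

\begin{lemma}\label{lem:diff}
We have
\[|\p|\leq C\varrho(1+t)\,,\qquad K|\nabla\beta|=|\tilde j-j|\leq C\varrho e^{-\gamma t}\,,\qquad|v|+|\nabla_Av|\leq C\varrho e^{-3\gamma t/4}\,,\]
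and $|(\nabla_A^2+\lambda)v|\leq C\varrho$.
\end{lemma}
\begin{proof}
The bound on $\p$ follows from~\eqref{eq:p}. As $\beta$ is bounded, we also have $|\beta|\leq C\varrho^{1/2}$, and hence $|\p|^2\leq C\varrho(1+t)^2$. The second estimate follows from~\eqref{eq:EL}, \eqref{eq:decay} and
\[\tilde j-j=\im\big(\bar v\nabla_Au+\bar{\hat u}\nabla_Av\big)-\p|\hat u|^2\,.\]
With~\eqref{eq:p}, it implies $|\Div\p|\leq C\varrho(1+t)$. Subtracting the equations for $\hat u$ and $u$ gives
\[(\nabla_A^2+\lambda)v=\lambda(|\hat u|^2\hat u-|u|^2u)+2i\p\cdot\nabla_{\hat A}\hat u+(i\Div\p-|\p|^2)\hat u\,.\]
The right side is bounded by $C\varrho(1+t)^2e^{-\gamma t}$. Apply Lemma~\ref{lem:agmon} with $\omega=e^{-\eta|x|+3\gamma t/4}$.
\end{proof}

\subsection{The induced field controls the difference}\label{sec:key}

\begin{proposition}\label{prop:key}
If $d$ is large, then $\delta\leq C\max_l|\beta(0,m_l)|$.
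\end{proposition}
\begin{proof}
Otherwise there is a sequence of pairs with $d\to\infty$, $\delta>0$ and $\beta(0,m_l)=o(\delta)$ for every $l$.

\emph{Step 1. Choice of a point.} By Lemma~\ref{lem:diff}, $e^{\gamma t/2}(|v|+|\nabla_Av|)\leq C\varrho e^{-\gamma t/4}$. Also, $\beta$ varies by at most $C\varrho e^{-\gamma T}$ on vertical segments contained in $\{t\geq T\}$. So, for a fixed large $T$, there are points $z_n$ with $t(z_n)\leq T$ and abscissa $x_n$, at which
\begin{equation}\label{eq:max}
e^{\gamma t/2}(|v|+|\nabla_Av|)+|\beta|\geq\varrho_n/2\,,\qquad\varrho_n:=\varrho(x_n)\,.
\end{equation}
The left side is bounded, and so is $\varrho_n$. Passing to a subsequence, either $x_n$ converges or $x_n\to\pm\infty$. Move the origin to the point with abscissa $x_n$ on the nearest interface. In the new coordinates $\varrho\leq\varrho_ne^{\eta|x|}$. If $x_n\to\pm\infty$, then $\varrho=\varrho_ne^{\pm\eta x}$ on every bounded set for large $n$.

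\emph{Step 2. The difference tends to zero.} The potentials $A$ and $\hat A$ are axial near the interface and agree on it. By Corollary~\ref{cor:local}, after a common change of gauge and along a subsequence, $U\to(f,a_*)$ and $\hat U\to(e^{i\theta_0}f,a_*)$ for a constant $\theta_0$. If $x_n$ converges, then $e^{i\theta_0}=1$ by~\eqref{eq:meet}. Otherwise $|e^{i\theta_0}-1|f\leq Ce^{\pm\eta x}$ for all $x$, and again $e^{i\theta_0}=1$. Hence~\eqref{eq:max} gives $\varrho_n\to0$.

\emph{Step 3. Linearization.} By Lemma~\ref{lem:diff} and elliptic estimates, a subsequence of $\varrho_n^{-1}(v,-p_1)$ converges to a pair $V=(v_\infty,\alpha)$. The convergence of $v/\varrho_n$ is in $C^1_{\rm loc}$, and $\beta/\varrho_n\to\alpha_y$ locally uniformly. We have $V\neq0$ by~\eqref{eq:max}, and
\[\alpha(x,0)=0\,,\qquad|v_\infty|+|\nabla_*v_\infty|+|\nabla\alpha_y|\leq Ce^{\eta|x|-\gamma|y|/2}\,.\]
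Subtract the weak forms of~\eqref{eq:EL} for $\hat U$ and $U$, and divide by $\varrho_n$. Since $\varrho_n\to0$, we get $Q(V,V')=0$ for all smooth compactly supported $V'$.

At each infinite end of $J$, the function $\alpha_y$ converges exponentially to a limit independent of $x$. This limit is zero. If $x_n$ converges, this follows from $\beta(0,m_l)=o(\delta)$ and the bound on $\nabla\beta$. Otherwise it follows from $|\alpha_y|\leq e^{\pm\eta x}$.

Thus $e^{-2\eta|x|}V\in X$. Proposition~\ref{prop:linear} and $\alpha(x,0)=0$ give $V=(i\theta f,0)$ with $\theta$ constant. Finally $\theta=0$, by~\eqref{eq:meet} in the first case and by $|v_\infty|\leq e^{\pm\eta x}$ in the second. This contradicts $V\neq0$.
\end{proof}

\subsection{Exchanging two ground states}

\begin{proposition}\label{prop:swap}
Let $d$ be large. Suppose that $U$ and $\tilde U$ meet at $(x_i,\tilde x_i)$ for $1\leq i\leq n$, where $x_{i+1}-x_i\geq2$ and $\tilde x_{i+1}-\tilde x_i\geq2$. Let $\delta_i$ be the number $\delta$ for the translates $U(\cdot+x_i)$ and $\tilde U(\cdot+\tilde x_i)$. Then $\sum_i\delta_i^2\leq C$.
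\end{proposition}
\begin{proof}
Consider first one meeting, placed at $(0,0)$. By Proposition~\ref{prop:key}, $\delta\leq C$. Let $\nu_l$ be the affine function with $\nu_l(\pm1)=\pm\frac12\chi_l(\pm1)$. On $[-1,1]$ we have $|\chi_l''|\leq\int_{I_l}|\partial_x\beta|\leq C\delta$, and $\chi_l(0)=0$. Hence
\[|\nu_l'|=\tfrac14|\chi_l(1)+\chi_l(-1)|\leq C\delta\,.\]
For $|x|\leq1$, define
\[V^\pm=(v^\pm,\p^\pm)=\Big(\frac{1\pm x}2\,v\,,\ \frac12\,\p\pm\Big(0,\sum_l\tau_l'\nu_l\Big)\Big)\,.\]
Then $U+V^++V^-=\hat U$. The order parameter and the second component of the potential of $U+V^+$ agree with those of $U$ at $x=-1$, and with those of $\hat U$ at $x=1$. For $U+V^-$ the roles are reversed. On $(-1,1)\times I$, consider
\[\Delta=\E(U+V^+)+\E(U+V^-)-\E(U)-\E(\hat U)\,.\]
The field energy contributes exactly
\[-2K\int\curl\p^+\curl\p^-=-\frac K2\int\beta^2+2K\int\Big(\sum_l\tau_l'\nu_l'\Big)^2\leq-(cd-C)\delta^2\,,\]
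by Proposition~\ref{prop:key} and $|\nabla\beta|\leq C\delta e^{-\gamma t}$.

The other terms contribute minus an average of their second derivatives at $U+s_+V^++s_-V^-$, $0\leq s_\pm\leq1$, in the directions $V^+,V^-$. We have
\[|v^\pm|+|\nabla_Av^\pm|\leq C\delta e^{-\gamma t/2}\,,\qquad|\p^\pm|\leq C\delta(1+t)\,.\]
Each term of the second derivative contains two order parameters or covariant derivatives of them. By~\eqref{eq:decay} and $\delta\leq C$, it is bounded by $C\delta^2(1+t)^2e^{-\gamma t}$, whose integral is $\mathcal O(\delta^2)$. Hence $\Delta\leq-\delta^2$ for large $d$.

Now perform this exchange at all the meetings, and glue the pieces after changes of gauge. The restrictions of $U$ to $[x_1-2,x_n+2]$ and of $\tilde U$ to $[\tilde x_1-2,\tilde x_n+2]$ are replaced by two configurations with $|u|\leq1$. These have the same total length $T$, and their end windows are pieces of ground states. Lemma~\ref{lem:mean} gives $\mathsf eT-C\leq\mathsf eT+C-\sum_i\delta_i^2$.
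\end{proof}

\section{Proof of Main Results}\label{sec:main}

\subsection{Proof of Theorem~\ref{thm:F}}
We write $\phi=\phi_1$, and use the axial gauge with $a(x,0)=0$.

\subsubsection{A conserved quantity}
For a ground state, which is smooth in case (F), set
\[\mathcal H=\int_I\Big(|D_2u|^2-|D_1u|^2-\lambda|u|^2+\frac\lambda2|u|^4+K(1-B^2)\Big)\,dy\,.\]
We have $D_1D_2u=D_2D_1u-iBu$ and $K\partial_xB=-j_2$. Thus
\[\mathcal H'=-2\re\int_I\overline{D_1u}\,\big(\nabla_A^2u+\lambda(1-|u|^2)u\big)\,dy=0\,.\]

We claim that \emph{two ground states which meet at $(0,0)$ and have the same $\mathcal H$ are gauge equivalent}. Subtract the two expressions at $x=0$. By~\eqref{eq:decay} and Lemma~\ref{lem:diff}, the terms containing the order parameter differ by $\mathcal O(\delta)$. So $\int_I(B+\tilde B)\beta\,dy=\mathcal O(\delta)$. Moreover,
\[\beta(0,y)=\beta(0,0)+\mathcal O(\delta e^{-\gamma t})\,,\qquad\int_I(B+\tilde B)\,dy\geq d\,.\]
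Hence $|\beta(0,0)|\leq C\delta/d$. Proposition~\ref{prop:key} gives $\delta\leq C\delta/d$, so $\delta=0$ for large $d$.

\subsubsection{Periodicity and symmetry}
By~\eqref{eq:dphi}, there is a unique $\ell>0$ with $\phi(\ell)=\phi(0)+2\pi$. The claim applies to $U$ and $U(\cdot+\ell)$. So $a$ is $\ell$-periodic, and $u(x+\ell,y)=e^{i\vartheta}u(x,y)$ for a constant $\vartheta$.

The ground state $\big(\overline{u(x,-y)},-a(x,-y)\big)$ has the same $\phi$ and $\mathcal H$ as $U$. By the claim, $a$ is odd in $y$ and, after a constant change of phase, $u(x,-y)=\overline{u(x,y)}$. Then $\phi=-2\arg u(\cdot,d/2)$ modulo $2\pi$, which gives $e^{i\vartheta}=-1$. This proves Item~(1).

\subsubsection{Uniqueness}
Denote the mean over a period by $\langle\cdot\rangle$. By Lemma~\ref{lem:mean}, the mean energy per unit length of $\big(u(\sigma x,y),\sigma a(\sigma x,y)\big)$ is at least $\mathsf e$, with equality at $\sigma=1$. Differentiating in $\sigma$, we find
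\begin{equation}\label{eq:virial}
\Big\langle\int_I\big(|D_1u|^2-Bh\big)\,dy\Big\rangle=0\,.
\end{equation}
Since $\int_I\g\,dy-\mathcal H=2\int_I(|D_1u|^2-Bh)\,dy$, every ground state has $\mathcal H=\mathsf e$. Any two ground states meet at $(0,0)$ after a translation of one of them. The claim now gives uniqueness.

\subsubsection{The period}
Put $h_0=h(0,0)$. By~\eqref{eq:decay}, $h_0\to0$ as $d\to\infty$, and $|h-h_0|\leq Ce^{-2\gamma t}$ on a period. Corollary~\ref{cor:local} and~\eqref{eq:ids} show that $\int_I|D_1u|^2\,dy$ and $\int_IB(h-h_0)\,dy$ both tend to $2\int_0^\infty a_*^2f^2$, uniformly in $x$. So~\eqref{eq:virial} gives $dh_0\to0$. By~\eqref{eq:dphi},
\[\frac{2\pi}\ell=\langle\phi'\rangle=2a_*(0)+d-\frac2K\int_0^\infty h_*+o(1)=d-2\xi_*+o(1)\,.\]
This is Item~(3). Item~(2) follows from Proposition~\ref{prop:zeros}, after a translation. \qed

\subsection{Proof of Corollary~\ref{cor:stripes}}
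Extend the pair $(u,a)$ of Theorem~\ref{thm:F} by even reflections across the lines $y=(m+\frac12)d$. The result has the stated periods and zeros. Its restriction to each stripe is a ground state of that stripe, so it is a ground state in $\R^2$. Its energy per unit area is $\mathsf e/d$.

Consider a periodic competitor. Truncating $|u|$ at $1$ lowers the energy strictly unless $|u|\leq1$ already, so we may assume this bound. By Lemma~\ref{lem:mean}, each stripe has mean energy at least $\mathsf e$. If equality holds, each stripe carries a ground state, since a local improvement could be repeated periodically.

Reflect one stripe onto its neighbour. We obtain two ground states of the same film, with the same $|u|$ and $j_1$ on one face. Near that face, taking $B_0=1$, the functions $|u|>0$ and $h$ solve
\[\Delta|u|=|u|^{-3}|\nabla h|^2-\lambda(1-|u|^2)|u|\,,\qquad\Div(|u|^{-2}\nabla h)=h/K-1\,,\]
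with $\partial_y|u|=h=0$ on the face. They are analytic up to the face, by the analytic regularity of elliptic boundary problems~\cite{Mo}. Since $\partial_yh=-j_1$, the two solutions have the same Cauchy data, so they agree near the face. As $|u|^2$ is analytic in the film, they have the same zeros. By Theorem~\ref{thm:F} they are gauge equivalent. Thus neighbouring stripes are mirror images. \qed

\subsection{Proof of Theorem~\ref{thm:B}}
By~\eqref{eq:dphi}, for each ground state we can write $\phi_2=\Gamma(\phi_1)$, with
\begin{equation}\label{eq:slope}
\Gamma'=\frac{d_2}{d_1}\big(1+\mathcal O(d^{-1/2})\big)\,.
\end{equation}
In the rest of this proof, $(d_1,d_2)$ ranges over a compact subset of $[d_0,\infty)^2$, on which the constants may depend.

\subsubsection{All ground states have the same mean slope}
We claim that, for every $\varepsilon>0$, there is $S_0$ such that
\begin{equation}\label{eq:claim}
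\big|\big(\Gamma(\sigma+S)-\Gamma(\sigma)\big)-\big(\tilde\Gamma(\tilde\sigma+S)-\tilde\Gamma(\tilde\sigma)\big)\big|\leq\varepsilon S
\end{equation}
for all $S\geq S_0$, all $\sigma,\tilde\sigma\in\R$, and all ground states $U,\tilde U$ of the same film.

Suppose that~\eqref{eq:claim} fails for a large $S$. Adding a multiple of $2\pi$ to $\tilde\phi_1$, we may assume $|\sigma-\tilde\sigma|\leq2\pi$. Then $Z=\tilde\Gamma-\Gamma$ changes by at least $\varepsilon S-C$ over $[\sigma,\sigma+S]$. Taking first hitting times, we find points $\sigma_1<\dots<\sigma_n$ of this interval, with $n\geq\varepsilon S/4\pi$, at which $Z$ equals consecutive multiples of $2\pi$. The two states meet at
\[(x_i,\tilde x_i)=\big(\phi_1^{-1}(\sigma_i),\tilde\phi_1^{-1}(\sigma_i)\big)\,.\]

For at least $n/2-1$ indices, $\sigma_{i+1}-\sigma_i\leq8\pi/\varepsilon$. By~\eqref{eq:dphi} and Lemma~\ref{lem:diff},
\[|\tilde\phi_l'(\tilde x_i+x)-\phi_l'(x_i+x)|\leq C\delta_ie^{\eta|x|}\qquad(l=1,2)\,.\]
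For those indices, integration gives $2\pi=|Z(\sigma_{i+1})-Z(\sigma_i)|\leq C_\varepsilon\delta_i$.

Since $Z$, $\phi_1$ and $\tilde\phi_1$ are Lipschitz, the gaps $x_{i+1}-x_i$ and $\tilde x_{i+1}-\tilde x_i$ are bounded below. So we can keep a fixed proportion of those indices in such a way that all gaps are at least $2$. Proposition~\ref{prop:swap} then bounds $n$, and hence $S$, in terms of $\varepsilon$. This proves the claim.

\subsubsection{Conclusion}
Apply~\eqref{eq:claim} on consecutive intervals of length $S_0$. Every limit point of $\tilde\Gamma(\sigma)/\sigma$, as $\sigma\to\pm\infty$, lies within $\varepsilon$ of $(\Gamma(S_0)-\Gamma(0))/S_0$. Since $\varepsilon$ is arbitrary, the limit $r$ exists and is common to all ground states, and
\begin{equation}\label{eq:r}
\Big|r-\frac{\Gamma(S_0)-\Gamma(0)}{S_0}\Big|\leq\varepsilon\,.
\end{equation}

Take a convergent sequence of widths, and a ground state for each, with $\phi_l(0)\in[0,2\pi]$. By Section~\ref{sec:gauge}, a subsequence converges to a ground state of the limiting film, and the functions $\Gamma$ converge locally uniformly. Since $S_0$ is uniform, \eqref{eq:r} shows that $r$ is continuous. The estimate for $r$ follows from~\eqref{eq:slope}.

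Over a period of a periodic ground state, $\phi_1$ and $\phi_2$ increase by positive multiples of $2\pi$, so $r$ is rational. Finally, for fixed $d_1$, the continuous function $r(d_1,\cdot)$ is unbounded. It therefore takes uncountably many irrational values. \qed

\appendix
\section{The Zeros of the Order Parameter}

\begin{proposition}\label{prop:zeros}
In case {\rm(F)}, for large $d$, the ground state has exactly one zero per period. This zero lies on $y=0$, is non-degenerate, and has degree one.
\end{proposition}

\begin{proof}
We use Items~(1) and~(3) of Theorem~\ref{thm:F}, in the gauge $a(x,0)=0$. Put
\[L=\frac d2\,,\qquad k=\frac{2\pi}\ell\,,\qquad\epsilon(y)=e^{-\gamma t}\,,\qquad\bar a(y)=\langle a\rangle\,,\qquad s(y)=\frac k2-\bar a(y)\,.\]
By~\eqref{eq:decay}, $|\partial_xa|\leq C\epsilon$, so $a^\circ=a-\bar a$ satisfies $|a^\circ|\leq C\epsilon/k$. Let $\|\cdot\|$ denote the root mean square over a period, and let $N(y)=\|u(\cdot,y)\|$. With $\mathsf P=-i\partial_x+\bar a$, we have
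\begin{equation}\label{eq:fourier}
u=\sum_{n\in\Z}u_n(y)e^{-i(n-\frac12)kx}\,,\qquad u_{yy}=(\mathsf P+a^\circ)^2u-\lambda(1-|u|^2)u\,,
\end{equation}
and $u_0(y)=\overline{u_1(-y)}$. The eigenvalues of $\mathsf P$ are $\bar a-(n-\frac12)k$, and
\begin{equation}\label{eq:square}
(\mathsf P+a^\circ)^2=\mathsf P^2+2\mathsf Pa^\circ+\mathcal O(\epsilon)\,.
\end{equation}

\emph{Step 1. A comparison function.} On $y=L$, the mean of $\partial_x\arg u$ is $-k/2$. Hence $s(L)=-\langle j_1/|u|^2\rangle$ there. By Corollary~\ref{cor:local}, $s(L-t)\to a_*(t)$ locally uniformly as $d\to\infty$.

Fix a large $T$ and put $L'=L-T$. For large $d$, we have $\bar a'\geq1/2$ on $[-L',L']$ and $s\geq T/2$ on $[-L,L']$. Define $\varphi$ on $[-L,L']$ by
\[\varphi''=\mathcal V\varphi\,,\qquad\mathcal V=s^2-\lambda+\lambda N^2\,,\qquad\varphi'(-L)=0\,,\qquad\varphi(L')=f(T)\,.\]
It is positive and increasing. The function $\mu=\varphi'/\varphi$ satisfies
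\[(\mu-s)'=-(\mu+s)(\mu-s)+\mathcal O(1)\,.\]
Since $s=k+\mathcal O(1)$ on $[-L,-L+1]$, it follows for large $T$ and $d$ that
\begin{equation}\label{eq:mu}
|\mu-s|\leq1\quad\text{and}\quad\mu\geq1\qquad\text{on }[-L+1,L']\,.
\end{equation}
Set $\Psi(y)=\varphi(\min(|y|,L'))$.

\emph{Step 2. The bound $N\leq C\Psi$.} On $[0,L']$ we have $\|\mathsf Pu\|\geq sN$. By~\eqref{eq:fourier} and Kato's inequality, $N''\geq(\mathcal V-C\epsilon)N$ in the sense of distributions, with $C$ independent of $T$. Also $N'(0_+)\geq0$, because $N^2$ is smooth and even. Let $M=\max_{[0,L']}N/\varphi$. Integrating $\big(\varphi^2(N/\varphi)'\big)'\geq-CM\epsilon\varphi^2$ twice gives
\[M\leq\frac{N(L')}{f(T)}+M\Big(\mu(0)\varphi(0)^2\int_0^{L'}\varphi^{-2}+C\int_0^{L'}\varphi(y)^{-2}\int_0^y\epsilon\varphi^2\;dy\Big)\,.\]
By~\eqref{eq:mu}, the first term in the bracket tends to $1/2$ as $d\to\infty$, and the second is at most $Ce^{-\gamma T}$. We now fix $T$ so that the bracket is at most $3/4$ for large $d$, and allow constants to depend on $T$. Then $N\leq C\Psi$ on $[-L,L]$.

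\emph{Step 3. The higher modes.} Let $u^\perp$ be the sum of the modes with $n\neq0,1$, and let $q=\|u^\perp\|^2$. On $[-L',L']$ we have $|\bar a|\leq k/2$, so $\|\mathsf Pu^\perp\|^2\geq k^2q$. By~\eqref{eq:fourier}, \eqref{eq:square} and Cauchy's inequality,
\[q''\geq(1.2\,k)^2q-C\epsilon^2\Psi^2\,.\]
Moreover $q\leq C\epsilon^2\Psi^2$ at $\pm L'$, and $\ln(\epsilon^2\Psi^2)$ has slope at most $k+C\leq1.1\,k$ in absolute value. Comparison with the Green function of $-\partial_y^2+(1.2\,k)^2$ gives $q\leq C\epsilon^2\Psi^2$ on $[-L',L']$.

\emph{Step 4. The two main modes.} We have $u_1''=\mathcal Vu_1+\mathcal O(\epsilon\Psi)$ and $u_1'(-L)=0$. Hence
\[\big|\varphi^2(u_1/\varphi)'\big|(y)\leq C\int_{-L}^y\epsilon\Psi\varphi\leq C(\epsilon\Psi\varphi)(y)\,.\]
The last inequality holds because, by~\eqref{eq:mu}, the derivative of $\ln(\epsilon\Psi\varphi)$ is at least $-1$ on $(-L,-L')$, at least $|y|-3$ on $(-L',0)$, and at least $1$ on $(0,L')$.

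On $[-L',L']$, the function $\ln(\epsilon\Psi/\varphi)$ increases with $|y|$ at rate at least $\gamma$. Integrating from $0$, we get $|u_1-c_0\varphi|\leq C\epsilon\Psi$, where $c_0=u_1(0)/\varphi(0)$. Therefore
\begin{equation}\label{eq:two}
\big\|u-c_0\varphi(y)e^{-ikx/2}-\bar c_0\varphi(-y)e^{ikx/2}\big\|\leq C\epsilon\Psi\qquad(|y|\leq L')\,.
\end{equation}

As $d\to\infty$, $\varphi(L-t)$ converges on $[T,\infty)$ to the bounded solution of $\psi''=(a_*^2-\lambda+\lambda f^2)\psi$ with $\psi(T)=f(T)$, which is $f$. Also $|u_1(L-t)|\to f(t)$, because $\partial_x(e^{ikx/2}u)$ is bounded at fixed $t$ and $\ell\to0$. Taking $t$ large shows that $|c_0|\to1$.

\emph{Step 5. Conclusion.} Consider a sequence $d\to\infty$ and zeros at heights $y_d\geq0$. By Corollary~\ref{cor:local}, $L-y_d\to\infty$, so $\epsilon(y_d)\to0$. The functions
\[(X,Y)\mapsto u(X/k,\,y_d+Y/k)/\varphi(y_d)\]
are bounded in $L^2_{\rm loc}$ and solve elliptic equations with bounded coefficients. They are therefore compact in $C^1_{\rm loc}$. If $ky_d\to\infty$, then $\varphi(-y_d)/\varphi(y_d)\to0$, and~\eqref{eq:two} shows that no limit has a zero. This is impossible, so all zeros lie in $|y|\leq C/k$.

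The same rescaling at height $0$ gives, along subsequences and in $C^1_{\rm loc}$,
\[\frac{u(X/k,Y/k)}{\varphi(0)}\longrightarrow2\cos\frac{X-X_0+iY}2\]
for some real $X_0$. The limit is holomorphic, with one simple zero per period. Hence $u$ has exactly one zero per period for large $d$, and this zero is non-degenerate of degree one. By the symmetry in $y$, it lies on $y=0$.
\end{proof}

\end{document}
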